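\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
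\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\step}[1]{\vskip.7em\noindent\emph{Step #1.}}

\title{Shimura varieties have Hecke-equivariant integral models\\ at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Shimura variety has a quasi-projective integral model whose integral points are the points of potentially good reduction, and on which, above every prime $p$, all prime-to-$p$ Hecke correspondences are finite and preserve an ample line bundle. We deduce this from a local result for adjoint groups: for any $p$ and any level at $p$, the prime-to-$p$ tower has a $G(\A_f^p)$-equivariant model with eventually \'etale transition maps.
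\end{abstract}

\section{Introduction}

The moduli space of principally polarized abelian varieties over $\Z_p$ has two basic properties. Its integral points are detected by $\ell$-adic monodromy, by the criterion of N\'eron--Ogg--Shafarevich. Its prime-to-$p$ Hecke correspondences remain finite in characteristic $p$, and they preserve the ample Hodge bundle.

Bakker and Tsimerman \cite{BT} established the first property for an arbitrary Shimura variety $S=S_K(G,X)$ with reflex field $E$. Let $V_\ell$ be the $\ell$-adic local system attached to a faithful representation of $G^{\ad}$. For a finite place $v\nmid\ell$, let $S_v^{\ell-pun}\subset S(\ol E_v)$ be the set of points at which $V_\ell$ is potentially unramified. Given $\ell$, they construct a model over $\cO_E$ whose integral points at each $v\nmid \ell$ are $S_v^{\ell-pun}$, and to which $V_\ell$ extends if its monodromy is torsion-free. The construction involves many choices of blow-ups, and the result need not be compatible with any Hecke correspondence.

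The purpose of this paper is to obtain both properties on a single model. We write $\omega$ for the canonical bundle of the Shimura tower, a power of which descends to $S$.

\begin{thm}\label{global}
Let $S=S_K(G,X)$ be any Shimura variety. There are a normal quasi-projective integral model $\cS$ over $\cO_E$, projective if $S$ is proper, and an ample line bundle $\cL$ on $\cS$ extending a power of $\omega$, such that the following hold for every prime $p$ and every place $v\mid p$.
\begin{enumerate}
\item We have $\cS(\cO_{\ol E_v})=S_v^{\ell-pun}$ for every $\ell\neq p$. In particular, all CM points are integral.
\item For every $g\in G(\A_f^p)$, the Hecke correspondence $S\leftarrow S_{K\cap gKg^{-1}}\to S$ extends over $\cO_{E,(v)}$ to a correspondence on $\cS$ whose two maps are finite, and the two pullbacks of $\cL$ agree.
\item These maps are \'etale if $K$ has torsion-free image in $G^{\ad}(\Q_\ell)$ for each $\ell$ with $g_\ell\neq1$. Every $V_\ell$ with $\ell\ne p$ and torsion-free monodromy extends over $\cO_{E,(v)}$.
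\end{enumerate}
\end{thm}

For Shimura varieties of abelian type, equivariant models come from moduli of abelian varieties \cite{Ki2,KP}, and the locus of potentially good reduction is studied in \cite{IM}. For general Shimura varieties, equivariant models are known at all but finitely many unspecified places, by Bakker--Shankar--Tsimerman \cite{BST}; see also \cite{KlP,MY}. We treat the remaining places by the following more precise result. It makes no assumption on $p$, on $G_{\Q_p}$, or on the level at $p$.

\begin{thm}\label{local}
Let $G$ be adjoint, let $v\mid p$, and let $K_p\subset G(\Q_p)$ be a compact open subgroup. There are a flat $\cO_{E,(v)}$-scheme $\wt\cS$ with generic fiber $\varprojlim_{K^p}S_{K_pK^p}$ and a line bundle $\cL$ on $\wt\cS$ extending a power of $\omega$, such that the action of $G(\A_f^p)$ extends to $(\wt\cS,\cL)$ and:
\begin{enumerate}
\item For every compact open $K^p$, the quotient $\cS_{K^p}=\wt\cS/K^p$ is a normal quasi-projective model of $S=S_{K_pK^p}$, projective if $S$ is proper. A power of $\cL$ descends to an ample line bundle on it.
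\item For all sufficiently small $K^p$, the map $\wt\cS\to\cS_{K^p}$ is a pro-\'etale $K^p$-torsor. Thus at such levels all prime-to-$p$ Hecke correspondences are finite \'etale, and all $V_\ell$ with $\ell\neq p$ extend.
\item We have $\cS_{K^p}(\cO_{\ol E_v})=S_v^{\ell-pun}$ for every $\ell\neq p$.
\end{enumerate}
\end{thm}

The model is defined by the linear system spanned by all Hecke translates of finitely many pluricanonical forms, in the spirit of Sumihiro's equivariant Chow lemma \cite{Su}. The Hodge--Tate period map shows that these translates are $p$-adically bounded. The sheaf they generate is therefore coherent, provided that it descends to finite level. For this we need the whole prime-to-$p$ tower to be unramified at points of good reduction, an analogue of Raynaud's criterion which we prove by moving a ramified point towards the ordinary locus of a larger Shimura variety. The use of $G(\Q_p)$ to move Hodge--Tate periods goes back to Scholze \cite{Sch}, and enlarging $G$ by a totally real field is a device of Piatetski-Shapiro and Borovoi.

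\begin{remark}
\begin{enumerate}
\item The independence of $\ell$ in Theorem \ref{global}(1), and the good reduction of all points when $S$ is proper, are questions raised in \cite[Remark 1.1]{BT}. For us they are a first step (Proposition \ref{indep}). The main point is the Hecke action on a polarized model.
\item We use Du's recent relative $p$-adic monodromy theorem (Theorem \ref{du}) once, in Proposition \ref{raynaud}. It is not needed if one replaces $G(\A_f^p)$ in Theorem \ref{local} by $\prod_{\ell\in\Sigma}G(\Q_\ell)$, with the level fixed outside $\Sigma$, where $\Sigma\not\ni p$ is finite and contains a prime at which $G$ is quasi-split. In that case Proposition \ref{indep} already gives the required unramifiedness at torsion-free levels.
\item We do not claim that our models are unique, or that they are smooth at hyperspecial level.
\end{enumerate}
\end{remark}

\section{Background}

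Until \S\ref{sec:global} we assume that $G$ is adjoint, with Lie algebra $\fg$, and we fix $v\mid p$. The letters $\ell,\ell'$ denote primes different from $p$, and $F$ denotes a finite extension of $E_v$, with Weil group $W_F$ and inertia group $I_F$. Integral models of varieties are flat, separated and of finite type.

\subsection{Local systems}

Our reference for Shimura varieties is \cite{Mi}. The group $G(\A_f)$ acts on the right on $\Sh=\varprojlim S_K$, and $\Sh(\bC)=G(\Q)\backslash X\times G(\A_f)$. We call $K=K_pK^p$ \emph{fine} if $K^p$ has torsion-free image in $G(\Q_\ell)$ for some $\ell$. Then $\Sh\to S=S_K$ is a $K$-torsor. A point $x$ of $S$ over a field, together with a geometric point $\tilde x$ of $\Sh$ above it, gives a Galois representation $\rho$ with values in $K$, defined by $\sigma\tilde x=\tilde x\rho(\sigma)$. We write $\rho_p,\rho_\ell$ for its components and $\rho^p$ for its prime-to-$p$ part. For $g\in G(\A_f)$ we have
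\begin{equation}\label{conj}
\sigma(\tilde xg)=\tilde xg\cdot g^{-1}\rho(\sigma)g .
\end{equation}
A point $x\in S(F)$ lies in $S_v^{\ell-pun}$ iff $\rho_\ell(I_F)$ is finite. By \eqref{conj} this is a $G(\A_f)$-invariant condition on $\tilde x$, so it makes sense at every level. We write $\fg_\ell,\fg_p$ for the local systems given by the adjoint representation.

\begin{theorem}[{\cite[Theorem 2]{BT}}]\label{bt}
For each $\ell$ there is an integral model $\cX$ of $S$ over $\cO_E$ with $\cX(\cO_{\ol E_v})=S_v^{\ell-pun}$ for all $v\nmid\ell$.
\end{theorem}

By Chow's lemma and normalization, we may take $\cX$ normal and quasi-projective over $\cO_{E,(v)}$. Note that $S(F)\cap S_v^{\ell-pun}=\cX(\cO_F)$ is compact. We also need Kisin's local constancy theorem \cite{Ki1}, in the following form.

\begin{lemma}\label{const}
Every $x\in S(F)$ is the center of a closed polydisc $D\subset S_F^{\mathrm{an}}$ over which the $\ell$-component of the torsor $\Sh\to S$ is pulled back from $x$.
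\end{lemma}

\begin{proof}
The structure group has an open normal pro-$\ell$ subgroup. The corresponding finite cover is constant on a small polydisc, and a polydisc has geometrically no nontrivial $\Z/\ell$-covers. So the torsor is geometrically trivial over $D$, which gives the claim.
\end{proof}

\subsection{Alterations}

We use de Jong's theorem \cite[5.13, 5.15]{dJ} in the following form. Let $Z$ be an integral quasi-projective scheme over $\cO_{E,(v)}$, $\cO_{E_v}$ or a finite field, with an action of a finite group $\Delta_0$. Then there is a projective alteration $Y\to Z$ with $Y$ regular, equivariant for a surjection of finite groups $\Delta\to\Delta_0$, such that $Y/\Delta\to Z/\Delta_0$ is generically purely inseparable. We call it a \emph{Galois alteration}.

Two elementary remarks will be used with it. First, through a closed point of a regular scheme of positive dimension there passes a regular one-dimensional germ not contained in a given nowhere dense closed subset. Second, let $\delta$ be an automorphism of finite order of a quasi-projective scheme over $\cO_{E_v}$ or its residue field $\F_q$, and let $n\geq 1$. Unramified descent gives a \emph{twist} of this scheme whose $\F_{q^n}$-points are the $\ol\F_q$-points fixed by $\delta\Fr^n$.

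\begin{lemma}\label{pointwise}
Let $\cY$ be regular, flat and of finite type over $\cO_{E,(v)}$ or $\cO_{E_v}$. Suppose that a torsor under a profinite group on the generic fiber is unramified at every point of $\cY(\cO_F)$, for every $F$. Then it extends to a torsor on $\cY$.
\end{lemma}

\begin{proof}
We may assume that the group is finite. Let $\cY'$ be the normalization of $\cY$ in the torsor. If it is not \'etale, then by purity some element $h$ of prime order lies in the inertia group of a vertical prime divisor. By \cite[Lemma 2.4]{KS}, a Galois cover of prime degree of an open subset of a normal excellent local scheme, if ramified along a divisor, is ramified on the normalization of some curve meeting that open subset. Applying this to $\cY'\to\cY'/\langle h\rangle$ at a closed point of the divisor gives a ramified $\cO_F$-point, a contradiction.
\end{proof}

Now let $Z$ be a quasi-projective $\F_q$-scheme with a lisse $\Q_\ell$-sheaf $\cV$ and a lisse $\Q_{\ell'}$-sheaf $\cV'$, and let $\delta$ be an automorphism of finite order of $(Z,\cV,\cV')$. We call $z\in Z(\ol\F_q)$ \emph{compatible} if, whenever $\delta^j\Fr^n$ fixes $z$ and $n\geq1$, its traces on $\cV_z$ and $\cV'_z$ are the same rational number.

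\begin{lemma}\label{traces}
Suppose that $Z$ is integral and that all points of a dense open subset are compatible. Let $w$ be a valuation of the function field with center $z_0\in Z$, such that $\delta$ preserves $w$ and acts trivially on its residue field. Then $\delta$ has the same trace on the stalks of $\cV$ and $\cV'$ at $z_0$.
\end{lemma}

\begin{proof}
Take a Galois alteration of $(Z,\langle\delta\rangle)$ and extend $w$ to it. Inertia groups surject in towers of normal field extensions, so $\delta$ has a lift in the inertia group of the extended valuation. We may thus assume that $Z$ is smooth.

Every point of $Z$ is then compatible. Indeed, after twisting we may assume that the point is rational and that the operator is Frobenius, and we may restrict to a smooth curve through the point meeting the given open set. On a smooth curve, two lisse sheaves with the same rational characteristic polynomials of Frobenius at almost all points have the same ones at all points \cite[Th\'eor\`eme 9.8]{De}.

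Let $z$ be a closed point in the closure of $z_0$, of degree $m$. It is fixed by $\delta$, with the same traces as at $z_0$. The traces $a_n$ of $\delta\Fr^{mn}$ on the two stalks agree for $n\geq1$. They agree for $n=0$ too, since $-a_0$ is the value at infinity of the rational function $\sum_{n\geq1}a_nT^n$.
\end{proof}

\subsection{Hodge--Tate periods}\label{sec:HT}

The local system $\fg_p$ is de Rham \cite{LZ}, and its filtered connection is the automorphic one \cite{DLLZ}. We recall the consequences, for which see \cite[\S4]{RC}. The first step of the Hodge--Tate filtration is a subbundle $T_S\otimes\widehat\cO(1)\subset\fg_p\otimes\widehat\cO$ on the pro-\'etale site, and this inclusion is the geometric Sen morphism of the tower.

Concretely, let $C$ be a complete algebraically closed extension of $E_v$, with $\Z_p(1)$ trivialized, and let $\tilde x\in\Sh(C)$. The stabilizer of the Hodge--Tate filtration is a parabolic $P(\tilde x)\subset G_C$. It is a point of a minuscule flag variety $\cF$ defined over $E_v$, and there is an isomorphism $\theta_{\tilde x}$ from the tangent space at $\tilde x$ to the nilradical $\fu(\tilde x)$ of $\Lie P(\tilde x)$. For $g\in G(\A_f)$ and for continuous automorphisms $\sigma$ of $C/E_v$ we have
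\begin{equation}\label{equiv}
P(\tilde xg)=g_p^{-1}P(\tilde x)g_p,\qquad \theta_{\tilde xg}\circ dg=\Ad(g_p^{-1})\circ\theta_{\tilde x},\qquad P(\sigma\tilde x)=\sigma P(\tilde x).
\end{equation}
The map $P$ is continuous on Berkovich spaces, and functorial in the Shimura datum.

Pulling back a $K_p$-invariant norm on $\fg\otimes\Q_p$ by $\theta$ gives norms on the fibers of $T_S$ and of $\omega$, which we call \emph{Hodge--Tate norms}. They are $G(\A_f^p)$-invariant by \eqref{equiv}. As $\theta$ is the inclusion of a subbundle, on a quasi-compact subset of $S^{\mathrm{an}}$ they are within bounded ratio of the norms defined by any integral structure.

\subsection{Ordinary points}

A point $P\in\cF(C)$ defines a modification $\cE_P$ of the trivial $G$-bundle on the Fargues--Fontaine curve \cite[\S3]{CS}. The \emph{Newton polygon} of a de Rham local system at a $C$-point is the Harder--Narasimhan polygon of the bundle obtained by modifying the trivial one along the de Rham lattice. For $\fg_p$ at $\tilde x$, this is the adjoint bundle of $\cE_{P(\tilde x)}$.

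\begin{theorem}[Du]\label{du}
Let $\mathbb L$ be a de Rham $\Z_p$-local system on a smooth rigid space over $E_v$. Every rank one point of the associated adic space has an open neighborhood on which the Newton polygon of $\mathbb L$ is constant.
\end{theorem}

Indeed, by \cite{Du1} this is equivalent to the local relative $p$-adic monodromy theorem at that point, which is \cite[Theorem 1.4]{Du2}.

Suppose that $G_{\Q_p}$ is quasi-split. We call $P\in\cF(C)$ \emph{ordinary} if it contains a Borel subgroup defined over $\Q_p$, and we call $x\in S(C)$ ordinary if $P(\tilde x)$ is. The ordinary parabolics form a compact $G(\Q_p)$-orbit in $\cF(E_v)$. The next lemma is a case of the Hodge--Newton decomposition.

\begin{lemma}\label{newton}
Whether $x$ is ordinary depends only on the Newton polygon of $\fg_p$ at $x$.
\end{lemma}

\begin{proof}
Fix a Borel subgroup $B$ over $\Q_p$. Let $\mu$ be the dominant cocharacter giving the type of the modification, and denote Galois averages by a bar. Reductions of $\cE_P$ to $B$ correspond to reductions of the trivial bundle. One of the latter has degree $-e$, with $e$ a nonnegative combination of positive coroots, and $e=0$ iff it is given by a Borel subgroup over $\Q_p$. The corresponding reduction of $\cE_P$ has degree $\ol{w\mu}-e$, where $w$ is the relative position of $P$ and the Borel at the point of modification \cite[\S2]{CFS}. Here $w\mu=\mu$ iff that Borel lies in $P$. Hence $P$ is ordinary iff $\cE_P$ has a reduction of degree $\ol\mu$.

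The Harder--Narasimhan vector $\nu_P$ of $\cE_P$ satisfies $\nu_P\leq\ol\mu$, and it determines $\cE_P$, the Kottwitz invariant being fixed \cite{Fa}, \cite[\S3.5]{CS}. It bounds the degree of every reduction, so it equals $\ol\mu$ for ordinary $P$. Thus $P$ is ordinary iff $\nu_P=\ol\mu$, that is, iff $\sum_{\alpha>0}\langle\alpha,\nu_P\rangle=\sum_{\alpha>0}\langle\alpha,\ol\mu\rangle$. The left side is the sum of the positive slopes of the adjoint bundle.
\end{proof}

\section{Ramification in the prime-to-$p$ tower}

We begin with a variant of Tate's lattice argument, which is used in \cite[\S6]{BST} to prove semisimplicity of Frobenius.

\begin{proposition}\label{indep}
The set $S_v^{\ell-pun}$ does not depend on $\ell$. If $S$ is proper, it is all of $S(\ol E_v)$.
\end{proposition}

\begin{proof}
We may assume that $K=K_\ell K^\ell$ is fine. Suppose that $x\in S(F)$ is not in $S_v^{\ell-pun}$, and that either $x\in S_v^{\ell'-pun}$ or $S$ is proper. By Grothendieck's monodromy theorem, after enlarging $F$ we have $\rho_\ell(I_F)=\exp(\Z_\ell N)$ with $N\neq0$ nilpotent. The image $\gamma$ of a Frobenius lift scales $N$ by a nontrivial power of $p$.

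The Zariski closure of $\gamma^\Z$ is commutative, and it acts on $\Q_\ell N$ by a character of infinite order. It therefore has a cocharacter over $\Q_\ell$ pairing nontrivially with this character. So there is $g\in G(\Q_\ell)$ commuting with $\gamma$ such that $\Ad(g^{-1})N=\ell^aN$ with $a>0$. For $n\geq0$ the representation $g^{-n}\rho g^n$ takes values in $K$. By \eqref{conj}, $\tilde xg^n$ defines a point $x_n\in S(F)$, at which inertia has image $\exp(\ell^{an}\Z_\ell N)$.

The $x_n$ lie in a compact set, namely $S(F)\cap S_v^{\ell'-pun}$ or $S(F)$. By Lemma \ref{const}, infinitely many of these images are conjugate under $K_\ell$. This is absurd, as they are nontrivial and shrink to the identity.
\end{proof}

We call the points of this common set \emph{good}. The rest of the section proves the following.

\begin{proposition}\label{raynaud}
If $K$ is fine and $x\in S_K(F)$ is good, then $\rho^p(I_F)=1$.
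\end{proposition}

We first treat ordinary points, by producing canonical lifts as attracting fixed points.

\begin{lemma}\label{ordinary}
Suppose that $G_{\Q_p}$ is quasi-split, $K$ is fine, and $x\in S_K(F)$ is good and ordinary. For $\sigma\in W_F$, the trace of $\Ad\rho_\ell(\sigma)$ is a rational number independent of $\ell$.
\end{lemma}

\begin{proof}
Let $P=P(\tilde x)$, and let $Q$ be the intersection of its conjugates under $\Gal(\ol\Q_p/\Q_p)$. This is a parabolic over $\Q_p$, and $Q(\Q_p)$ is the normalizer of $P$ in $G(\Q_p)$. As $P$ is defined over $E_v$, \eqref{equiv} shows that $\rho_p$ takes values in $Q(\Q_p)$. Write $Q=M\ltimes U$, and choose a central $t\in M(\Q_p)$ such that $\Ad(t^{-1})$ is topologically nilpotent on $\Lie U$. Note that $\fu(\tilde x)\subset(\Lie U)_C$.

The image of $\rho_p$ lies in a compact open subgroup $Q_0=M_0\ltimes U_0$ of $Q(\Q_p)$ with $t^{-1}Q_0t\subset Q_0$. We may change $K_p$, without affecting $\rho^p$, so that $K_p\cap Q(\Q_p)=Q_0$.

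\step1 Let $\Omega\subset S_K(F)$ be the set of good points $y$ having a lift $\tilde y$ with $P(\tilde y)=P$. It is compact and contains $x$. Such a lift is unique up to $Q_0K^p$, and its Galois representation takes values in $Q_0K^p$. Hence $\tilde y\mapsto\tilde yt$ defines a map $\varphi:\Omega\to\Omega$, which does not change $\rho^p$.

The analogous compact set at level $K\cap tKt^{-1}$ maps bijectively, hence homeomorphically, onto $\Omega$. So near each point $\varphi$ agrees with one analytic branch of the Hecke correspondence of $t$. By \eqref{equiv}, $\theta$ identifies the derivative of this branch with the restriction of $\Ad(t^{-1})$ to $\fu(\tilde x)$.

Give $S_K(F)$ the ultrametric $d$ coming from a projective embedding. On $\Omega$, the induced norm on tangent spaces is comparable with the Hodge--Tate norm. After replacing $t$ by a power, all the above derivatives therefore have norm less than $\frac12$. By compactness there is $r>0$ such that $d(\varphi y,\varphi y')\leq\frac12d(y,y')$ whenever $d(y,y')\leq r$. Choose $a\geq0$ and $b>0$ with $d(\varphi^ax,\varphi^{a+b}x)\leq r$. Then $\varphi^{a+nb}x$ converges to a fixed point $y$ of $\varphi^b$. By Lemma \ref{const}, $x$ and $y$ have conjugate $\rho_\ell$ for every $\ell$. It thus suffices to treat $y$, and we now let $\rho$ be the representation attached to $\tilde y$.

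\step2 Fix an $E$-isomorphism $\ol E_v\cong\bC$ and write $\tilde y=[h,c]$. For some $k\in K$ the element $t^bk$ fixes $\tilde y$, and $1$ is not an eigenvalue of its derivative there. So there is $\gamma\in G(\Q)$ which fixes $h$ and has no invariants in $T_hX$. The Lie algebra of its centralizer is then of type $(0,0)$. Hence $h$ factors through the connected center $T$ of $Z_G(\gamma)^\circ$, which is a torus over $\Q$. Thus $y$ is a CM point.

By the reciprocity law and \cite[Chapter III, Appendix]{Se}, the Hodge--Tate cocharacter of $c_p\rho_pc_p^{-1}$ is $\mu_h^{\pm1}$. Its parabolic $c_pPc_p^{-1}$ is defined over $E_v$. As $G$ is adjoint, a minuscule cocharacter of $T$ is determined by its parabolic. So $\mu_h$ is defined over $E_v$, and the reciprocity law applies to every $\sigma\in W_F$. It gives $\sigma[h,c]=[h,sc]$ with $s\in T(\Q_p)$. Therefore $c\rho(\sigma)=\beta sc$ for some $\beta\in G(\Q)$, and $\rho_\ell(\sigma)$ is conjugate to $\beta$ for every $\ell$.
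\end{proof}

\begin{proof}[Proof of Proposition \ref{raynaud}]
Let $\ell$ be a prime at which $K$ has torsion-free image, so that $\rho_\ell(I_F)=1$. Suppose that $\rho_{\ell'}(\tau_0)\neq1$ for some $\ell'$ and some $\tau_0\in I_F$.

\step1 We first replace $x$ by a point whose Hodge--Tate period is as general as possible. Let $D$ be a polydisc around $x$ satisfying Lemma \ref{const} for $\ell$ and $\ell'$. All its classical points are good. Let $\eta$ be its Gauss point, $F_\eta$ the completed residue field, and $C$ a completed algebraic closure of $F_\eta$. Since $F_\eta/F$ has ramification index one, $\tau_0$ lifts to an element $\tau$ of the inertia group of $F_\eta$. Choose $\tilde\eta\in\Sh(C)$ above $\eta$, and from now on let $\rho$ denote its representation. Then $\rho_\ell(\tau)=1$ and $\rho_{\ell'}(\tau)\neq1$.

Put $P=P(\tilde\eta)$ and $\fu=\fu(\tilde\eta)$. Let $H\subset G_{\Q_p}$ be the Zariski closure of the image of $\rho_p$, with Lie algebra $\fh$. The geometric Sen operators of a representation of $\Gal_{F_\eta}$ are functorial, so those of $\rho_p$ lie in $\fh_C$ \cite{Br,Oh}. They are computed from the tower of $p$-power roots of the coordinates $t_i$ of $D$. They are therefore the values at $\eta$ of the geometric Sen operators on $\{|t_i|=1\}\subset D$, which span $\fu$ by \S\ref{sec:HT}. Hence
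$$\fu\subset\fh_C.$$

Let $Q$ be minimal among the parabolics over $\Q_p$ containing $H$, and let $M$ be its reductive quotient. We denote images in $M$ by a bar. The group $\ol H$ is reductive, as otherwise it would lie in a proper $\Q_p$-parabolic of $M$ by the Borel--Tits theorem. Taking orthogonals for the Killing form in $\fu\subset(\Lie Q)_C$, we see that $P$ contains the unipotent radical of $Q$. So $P$ lies in the closed $Q$-orbit $\cF_Q\subset\cF$. This is a flag variety of $M$, whose tangent space at $P$ is dual to $\ol\fu$.

The form induced by the Killing form is nondegenerate on $\ol\fh$, because $\ol H$ is reductive, and $\ol\fu\subset\ol\fh_C$. So $\ol\fh_C$ surjects onto that tangent space, and the $H^\circ$-orbit of $P$ is dense in $\cF_Q$. Now a closed subvariety defined over $\ol\Q_p$ which contains $P$ also contains $\sigma P=\rho_p(\sigma)^{-1}P\rho_p(\sigma)$ for all $\sigma$ in an open subgroup of $\Gal_{F_\eta}$, and hence contains that orbit. We conclude that \emph{$P$ lies in no proper closed subvariety of $\cF_Q$ defined over $\ol\Q_p$.}

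\step2 We next move $\eta$ towards the ordinary locus while keeping it fixed by $\tau$. Choose a finite extension $L_p/\Q_p$ and a Borel subgroup $B\subset Q_{L_p}$ which contains $\rho_p(\tau)$ and a split maximal torus $T$. Let $\lambda$ be a regular $B$-dominant cocharacter of $T$. Let $B'$ be the Borel subgroup with $T\subset B'\subset Q_{L_p}$ whose image in $M$ is opposite to that of $B$. By Step 1, for every embedding $\iota:L_p\to\ol\Q_p$ the point $P$ lies in the open $\iota B$-orbit of $\cF_Q$. Its conjugates by $\iota\lambda(p^n)$ therefore converge to the point of $\cF_Q$ containing $\iota B'$.

Choose a totally real field $L$ with $L\otimes\Q_p=L_p$, and embed $(G,X)$ diagonally in the adjoint Shimura datum
$$(G',X')=(\Res_{L/\Q}G_L,\,X^{[L:\Q]}),$$
which has the same reflex field. The group $G'_{\Q_p}$ is quasi-split. Put $t=\lambda(p)^{-1}\in G'(\Q_p)$. By the above, the Hodge--Tate periods of the points $\tilde\eta t^n$ converge to a parabolic containing $\Res_{L_p/\Q_p}B'$, which is ordinary.

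The elements $t^{-n}\rho_p(\tau)t^n$, for $n\geq0$, lie in a compact subgroup of $B(L_p)$, hence in a compact open subgroup $K'_p\subset G'(\Q_p)$. Choose a compact open $K'^p\supset K^p$ with torsion-free image at $\ell$. This is possible because the nontrivial torsion elements of a compact $\ell$-adic Lie group form a closed set. Let $S'$ be the Shimura variety of $G'$ of level $K'_pK'^p$, and let $x_n\in S'(C)$ be the image of $\tilde\eta t^n$. By \eqref{conj}, $\tau$ fixes $x_n$. It acts trivially on the stalk of $\fg'_\ell$ at $x_n$ and nontrivially on that of $\fg'_{\ell'}$.

Let $\cX$ be a quasi-projective model of $S'$ over $\cO_{E_v}$ whose integral points are the good points. The point $x_n$ is in the image of a map to $S'^{\mathrm{an}}$ from a finite \'etale cover of $D$. The preimage of the rigid generic fiber of $\cX$ under this map is a quasi-compact open containing all classical points, so it is everything. Thus $x_n\in\cX(\cO_C)$.

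\step3 Fix a nonprincipal ultrafilter on the integers $n\geq0$; below, ``almost all'' refers to it. Let $\xi$ be the limit of the $x_n$ in the compact Berkovich generic fiber of $\cX$. It is ordinary, by continuity of the Hodge--Tate period. By Theorem \ref{du} and Lemma \ref{newton}, $\xi$ lies in an affinoid open $W$ of this generic fiber all of whose classical points are ordinary. After an admissible blow-up of $\cX$, we may assume that $W$ is the tube of an open subset $W_0$ of the special fiber.

Restrict to the connected component of $S'_{E_v}$ containing $\xi$. Normalize $\cX$ in a component of a Galois level cover which is torsion-free at $\ell$ and $\ell'$, and take a Galois alteration. We obtain a regular $\cY$ with an action of a finite group $\Delta$, such that $\cY/\Delta\to\cX$ is proper and birational. By Proposition \ref{indep} and Lemma \ref{pointwise}, $\fg'_\ell$ and $\fg'_{\ell'}$ extend to $\Delta$-equivariant lisse sheaves on $\cY$.

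For any $\delta\in\Delta$, every point of $\cY(\ol\F_q)$ above $W_0$ is compatible. Indeed, a point fixed by $\delta^j\Fr^m$ is a rational point of a twist of $\cY$, which is regular and still maps to $\cX$. It therefore lifts to a point of the twist over the integers of a local field with residue field $\F_{q^m}$. The image of this lift lies in $W$, so Lemma \ref{ordinary} applies.

\step4 As $S'$ is smooth, the $C^\tau$-point $x_n$ lifts to a $C^\tau$-point of $\cY/\Delta$, by the Lang--Nishimura lemma. So $x_n$ has a lift $y_n\in\cY(\cO_C)$ with $\tau y_n=\delta y_n$ for some $\delta\in\Delta$. Since $\tau$ acts trivially on the residue field of $C$, the reduction of $y_n$ lies in a connected component $Y_0$ of the fixed locus of $\delta$ in the special fiber. The pair $(\delta,Y_0)$ is the same for almost all $n$. By Step 2, along $Y_0$ the element $\delta$ acts trivially on $\fg'_\ell$ and nontrivially on $\fg'_{\ell'}$. Having finite order, it has different traces on them.

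Let $A$ be the quotient of the ultrapower of $\cO_C$ by the radical of $p$. This is a valuation ring of characteristic $p$, on which $\tau$ acts with trivial action on the residue field. The $y_n$ define a map $\Spec A\to\cY$ which intertwines $\tau$ and $\delta$. It sends the closed point into $Y_0$. It sends the generic point to a point above the center of $\xi$, hence above $W_0$. Let $Z$ be the closure of its image. Then $Z$ is integral and $\delta$-stable, and a dense open subset of it consists of compatible points. The valuation of its function field induced by $A$ satisfies the hypotheses of Lemma \ref{traces} and is centered in $Y_0$. So the two traces agree, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{local}}

Put $R=\cO_{E,(v)}$ and $\wt S=\Sh/K_p$. The group $G(\A_f^p)$ acts on sections of powers of $\omega$ over $\wt S$ by $(gs)(x)=s(xg)$.

\step1 We first find a birational model over which the tower is \'etale. Choose $K^p$ with $K=K_pK^p$ fine, and let $\cX_0$ be a quasi-projective model of $S=S_K$ over $R$ whose integral points are the good points. By Baily--Borel, a power $\omega^{k_0}$ embeds $S$ in a projective space. Replacing $\cX_0$ by the closure of the graph of this embedding, we may assume that $\omega^{k_0}$ extends to a line bundle $\cN$ on $\cX_0$.

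Take a Galois alteration $\cY\to\cX_0$ with group $\Delta$, working on each component. By Proposition \ref{raynaud} and Lemma \ref{pointwise}, the pullback of $\wt S$ extends to a $\Delta$-equivariant $K^p$-torsor $\wt\cY\to\cY$. Put $\wt\cX=\wt\cY/\Delta$.

If $k\in K^p$ fixes a geometric point of $\wt\cX$, then $\delta\tilde y=\tilde yk$ for some $\delta\in\Delta$ and some $\tilde y$ above the fixed locus $\cY^\delta$. The conjugacy class of $k$ is constant on each connected component of $\cY^\delta$. So only finitely many conjugacy classes of $K^p$ have fixed points, and some open normal subgroup acts freely. Replace $K^p$ by this subgroup, and put $\cX=\wt\cX/K^p$. Then:
\begin{itemize}
\item $\cX$ is normal and quasi-projective over $R$, and $\wt\cX\to\cX$ is a $K^p$-torsor;
\item there is a proper birational map $f:\cX_E\to S$, and an $\ol E_v$-point of $\cX$ is integral iff its image under $f$ is good.
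\end{itemize}

\step2 Choose an immersion $\cX\subset\bP^r_R$, with coordinates $u_0,\dots,u_r$, such that the complement of $\cX$ in its closure is the common zero locus of $u_0,\dots,u_m$. This can be arranged by a Veronese embedding. Below, $i$ ranges over $0,\dots,m$ and $j$ over $0,\dots,r$. The open sets $\cX_{u_i}$ cover $\cX$, and they are affine with coordinate rings generated by the $u_j/u_i$.

As $\omega$ is ample, for some multiple $k$ of $k_0$ there is a rational isomorphism $\cO(1)\dashrightarrow\omega^k$ which takes the $u_j$ to regular sections $s_j\in H^0(S,\omega^k)$. The set $f^{-1}(S_{s_i})$ is the nonvanishing locus of $f^*s_i$ in the generic fiber of $\cX_{u_i}$, so it is affine. As $f$ is proper and birational and $S$ is normal, $f$ is an isomorphism over $S_{s_i}$. Define
$$\Lambda=\sum_{g\in G(\A_f^p)}\ \sum_jR\cdot gs_j\ \subset\ H^0(\wt S,\omega^k).$$
By weak approximation, the prime-to-$p$ Hecke orbit of a point of $S(\bC)$ is dense in the connected component of that point. Hence $\Lambda$ has no base points on $\wt S$.

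\step3 Let $\wt\cJ$ be the $\cO_{\wt\cX}$-module generated by $\Lambda$ inside the rational sections of $\omega^k$. We claim that it is the pullback of a coherent sheaf $\cJ$ on $\cX$.

The Hodge--Tate norms of the $s_j$ are bounded on the good points, as these are the integral points of a model. Both the norm and the set of good points are $G(\A_f^p)$-invariant, so the same bound holds for every element of $\Lambda$. On the good points, the Hodge--Tate norm is comparable with the norm given by $\cN$. As $\wt\cX$ is normal, there is thus an integer $a$ with
$$\wt\cJ\subset p^{-a}\cN^{k/k_0}|_{\wt\cX}.$$
This subsheaf is $K^p$-stable. It therefore descends along the torsor $\wt\cX\to\cX$ to a quasi-coherent subsheaf of a line bundle on the Noetherian scheme $\cX$, which proves the claim.

In particular, there is a finite set $\Gamma\subset G(\A_f^p)$ such that the $gs_j$ with $g\in\Gamma$ generate $\wt\cJ$. Every point of $\wt S(\ol E_v)$ lifts to $\wt\cX$, and good points lift to integral points. Since the $\cX_{u_i}$ cover $\cX$, we obtain:
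\begin{itemize}
\item[$(*)$] The $gs_i$ with $g\in\Gamma$ have no common zero on $\wt S$. At every good point $x$, one of them satisfies $|gs_i(x)|\geq|s(x)|$ for all $s\in\Lambda$.
\end{itemize}

\step4 Let $R[\Lambda]\subset\bigoplus_nH^0(\wt S,\omega^{kn})$ be the graded algebra generated by $\Lambda$. We define $\wt\cS$ to be the normalization in $\wt S$ of the open subscheme
$$\bigcup_{g\in G(\A_f^p)}\ \bigcup_iD_+(gs_i)\ \subset\ \Proj R[\Lambda],$$
and $\cL$ to be the pullback of $\cO(1)$. By construction $G(\A_f^p)$ acts on $(\wt\cS,\cL)$, permuting the affine open sets $\cU_{g,i}$ on which $gs_i$ generates $\cL$.

The coordinate ring of $\cU_{1,i}$ is the integral closure of $R[\Lambda/s_i]$ in $\cO(\wt S_{s_i})$. It contains $\cO(\cX_{u_i})$, and hence also $\cO(\wt\cX_{u_i})$. So $\cU_{1,i}$ is the pullback along $\wt\cX\to\cX$ of the normalization of
$$\Spec\ \cO(\cX_{u_i})[\cJ/s_i].$$
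This scheme is of finite type over $R$ by Step 3. Its generic fiber is $S_{s_i}$, because $\cJ_E=f^*\omega^k$. Translating, we find that $\cU_{g,i}$ is a $gK^pg^{-1}$-torsor over a normal affine $R$-scheme of finite type. We also find that $\wt\cS$ has generic fiber $\wt S$.

An $\cO_{\ol E_v}$-point of $\cU_{1,i}$ gives one of $\cX$, so it is good. By translation, all integral points of $\wt\cS$ are good. Conversely, by $(*)$ every good point is an integral point of some $\cU_{g,i}$ with $g\in\Gamma$. These finitely many charts cover $\wt\cS$. Indeed, they cover the generic fiber by $(*)$. Their complement in any other chart is a closed set defined at finite level, and by flatness a closed point of it would be the reduction of an integral point, which is impossible.

It follows that every open subgroup $K_1^p$ of $\bigcap_{g\in\Gamma}gK^pg^{-1}$ acts freely on $\wt\cS$, with normal quotient of finite type. The bundle $\cL$ descends to this quotient. It is ample there, since the nonvanishing loci of the invariant sections $gs_i$, for $g\in\Gamma$, form an affine cover. At an arbitrary level, $\cS_{K^p}$ is the quotient of such a model by a finite group. So it is normal and quasi-projective, a power of $\cL$ descends to an ample bundle on it, and its integral points are the good points.

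Finally, suppose that $S$ is proper. Then every point is good by Proposition \ref{indep}. Each closed point of the closure of $\cS_{K^p}$ in a projective space is the reduction of a point of $S(\ol E_v)$, and so lies in $\cS_{K^p}$. Hence $\cS_{K^p}$ is projective. \qed

\section{Proof of Theorem \ref{global}}\label{sec:global}

Suppose first that $G$ is adjoint and $K=\prod_pK_p$. Choose a prime $\ell_0$, and let $K^0\subset K$ be obtained by replacing $K_{\ell_0}$ with a torsion-free open normal subgroup. For some multiple $N$ of $\ell_0$, the variety $S_{K^0}$ and the action of $K/K^0$ spread out to a smooth $\cS^0$ over $\cO_E[\frac1N]$ with ample relative canonical bundle. After enlarging $N$, we may assume the following for all $v\nmid N$.
\begin{itemize}
\item The integral points of $\cS^0$ at $v$ are the good points, by Theorem \ref{bt}.
\item If $\cT$ is smooth over $\cO_{E_v}$, then a map $\cT_{E_v}\to S_{K^0}$ extends to a map $\cT\to\cS^0$ whenever the pullback of $V_{\ell_0}$ extends to $\cT$. This is \cite[Theorem 1.3]{BST}.
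\end{itemize}

For $v\mid p$ with $p\nmid N$, let $\wt\cS_v$ be the normalization of $\cS^0\otimes\cO_{E,(v)}$ in $\Sh/K_p$. It is pro-\'etale over $\cS^0\otimes\cO_{E,(v)}$, by Proposition \ref{raynaud} and Lemma \ref{pointwise}. By the second property, each $g\in G(\A_f^p)$ extends to a map $\wt\cS_v\to\cS^0$, and so by normality to an endomorphism of $\wt\cS_v$. Thus $G(\A_f^p)$ acts on $\wt\cS_v$ and on its relative canonical bundle, and the conclusions of Theorem \ref{local} hold.

For the finitely many $v\mid N$, take $\wt\cS_v$ from Theorem \ref{local}. Gluing $\cS^0/(K/K^0)$ to the quotients $\wt\cS_v/K^p$ along the generic fiber gives a normal model over $\cO_E$. Suitable powers of the line bundles descend and glue to an ample line bundle on it.

For general $(G,X)$ and $K$, choose a product subgroup of $G^{\ad}(\A_f)$, compact and open, containing the image of $K$. Then $S$ is finite over the corresponding adjoint Shimura variety. Let $\cS$ be the normalization in $S$ of the model just constructed, and let $\cL$ be the pullback of its line bundle. Then $\cL$ is ample, $\cS$ is projective if $S$ is proper, and (1) holds. CM points are good by the reciprocity law, as in \cite{BT}.

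Now fix $v\mid p$, and let $\cT$ be the normalization of $\cS\otimes\cO_{E,(v)}$ in $\Sh(G,X)$. It is integral over the equivariant model of the adjoint tower, so $K\cdot G(\A_f^p)$ acts on $\cT$ and on the pullback of $\cL$. The quotient $\cT/(K\cap gKg^{-1})$ is the correspondence required in (2).

By Theorem \ref{local}(2), the stabilizer in $K$ of a geometric point of $\cT$ has finite image in $G^{\ad}(\A_f^p)$. It therefore acts trivially on any $V_\ell$ with torsion-free monodromy, and such a $V_\ell$ extends. If $K$ has torsion-free image in $G^{\ad}(\Q_\ell)$ whenever $g_\ell\neq1$, then all these stabilizers commute with $g$. They then lie in both $K\cap gKg^{-1}$ and $K\cap g^{-1}Kg$, so both maps of the correspondence are \'etale. This proves (3). \qed

\end{document}
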